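\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,algorithm,algorithmic}
\usepackage[body={15.2true cm,24true cm}]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{On the Global Convergence Rate of the Exact and Inexact\\
Rayleigh Quotient Iteration}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Hermitian Rayleigh quotient iteration (RQI) converges from almost
every starting vector, and its final convergence is cubic. These classical
results do not say how many iterations it takes. We prove that, for every
Hermitian matrix of order $n$, RQI with a uniformly random starting vector
reaches relative residual norm $\epsilon$ within
$O(\log\frac1\epsilon\,\log\frac{n}{\epsilon\delta})$ iterations, with
probability at least $1-\delta$. The method is not modified, nothing is
assumed about the eigenvalues, and the constant is absolute. For fixed
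$\epsilon$ the order in $n$ and $\delta$ is optimal. The result extends to
an arbitrary starting vector with a small Gaussian perturbation. The proof
shows that, in logarithmic coordinates, RQI multiplies volume by exactly
three and is stable when run backwards. The bound also holds for the inexact
RQI with any inner solver that delivers polylogarithmically many correct
digits. A fixed inner tolerance is not enough for such a solver independent
result, but it becomes enough after a simple change of the update.
\end{abstract}

\section{Introduction}\label{intro}

Let $A\in\mathbb{C}^{n\times n}$ be Hermitian, with eigenvalues
$\lambda_1\le\cdots\le\lambda_n$, $\lambda_1<\lambda_n$, and orthonormal
eigenvectors $x_1,\ldots,x_n$. Given $\epsilon>0$, we look for a unit vector
$u$ whose Rayleigh quotient $\theta=u^*Au$ satisfies
\begin{equation}\label{goal}
\|(A-\theta I)u\|\le\epsilon\,(\lambda_n-\lambda_1).
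\end{equation}
The Rayleigh quotient iteration (RQI) is one of the basic methods for this
task \cite{parlettbook}. Each outer iteration solves one linear system with
the matrix $A-\theta I$. When an iterative method such as MINRES solves these
systems approximately, one obtains the inexact RQI. In both cases the first
question about cost is how many outer iterations are needed.

The final phase of the iteration has been studied thoroughly. The exact RQI
converges cubically near an eigenvector \cite{ostrowski}. For the inexact
RQI, the effect of the inner tolerance on the local order is analyzed in
\cite{bgs06,notay,simoncini,smit,xue}. Jia \cite{jia} argues, under an
assumption on the direction of the MINRES residual, that a fixed tolerance
preserves cubic convergence. All these results start from a vector that is
already close to an eigenvector, and their constants depend on the eigenvalue
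gaps.

The global theory is qualitative. Parlett and Kahan \cite{pk} proved that the
residual norms of RQI never increase, and that the iterates approach either
an eigenvector or the bisectors of two eigenvectors; see also
\cite{parlett74}. Batterson and Smillie \cite{bs89} proved that the starting
vectors for which RQI fails have measure zero. Neither result bounds the
number of iterations, as is noted in \cite{bgs1}. No bound can hold for all
starting vectors, since the iteration stays arbitrarily long near a bisector.
A matrix with clusters at many scales offers many places at which to stall.

Global bounds are available for other methods. They include the power and
Lanczos methods with a random start \cite{kw}, the QR algorithm with
Wilkinson's shift \cite{wilkinson,hp}, the shift strategies of Banks,
Garza-Vargas and Srivastava \cite{bgs1,bgs3}, and spectral divide and conquer
\cite{colbrook}. The shift strategies among these are designed to break the
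symmetry that makes RQI stall. As far as we know, no bound depending only on
$n$ and the accuracy has been proved for RQI itself from a random start.

We prove such a bound here. Let the starting vector be proportional to
$v+\sigma g$, where $\|v\|\le1$, $0<\sigma\le1$ and $g$ is a standard
Gaussian vector. The choice $v=0$, $\sigma=1$ gives the uniform distribution
on the sphere. We show that, for every Hermitian $A$, RQI attains
\eqref{goal} within
\begin{equation}\label{mainbound}
C\,\log\frac1\epsilon\;\log\frac{n}{\epsilon\sigma\delta}
\end{equation}
iterations with probability at least $1-\delta$, where $C$ is an absolute
constant. For fixed $\epsilon$ and a uniform start, the order
$\log(n/\delta)$ cannot be improved.

The difficulty is that randomness enters only once. Stagnation is unstable,
but a stagnation that begins late acts on a vector that has passed through
many nonlinear steps, and these might have concentrated its distribution on
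the bad set. We exclude this by running the iteration backwards. In
logarithmic coordinates RQI is injective and has constant Jacobian
determinant, and the derivative of its $K$-step inverse is bounded by a
polynomial. A perturbation that destroys a late stagnation can therefore be
traded for an almost equally likely perturbation of the starting vector.

We then turn to the inexact RQI. We show that \eqref{mainbound} remains valid
for every inner solver if the inner systems are solved to polylogarithmically
many digits. A tolerance of order $n^{-1/2}$ can already destroy convergence,
so the global problem differs from the local one. A fixed tolerance suffices
if the update is changed at stagnating steps.

Section~\ref{general} develops the results that hold for every starting
vector, and Section~\ref{random} proves \eqref{mainbound}.
Section~\ref{inexact} treats the inexact RQI. Section~\ref{example} gives the
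lower bounds, and Section~\ref{conc} lists what remains open.

We write $\|\cdot\|$ for the 2-norm, $t_+=\max\{t,0\}$, and $\log$ for the
natural logarithm. The letter $C$ denotes absolute constants that may change
from line to line. Products and functions of vectors in $\mathbb{R}^n$ are
taken entrywise. Shifting and positive scaling of $A$ do not affect the
iterates, so in the proofs we assume $\lambda_1=0$ and $\lambda_n=1$ unless
stated otherwise.

\section{RQI and general convergence theory}\label{general}

Algorithm~\ref{alg} states the method. It is the exact RQI when all $\xi_k$
are zero, which we assume until Section~\ref{inexact}. If $\theta_k$ is an
eigenvalue, we follow the usual convention: the method returns a
corresponding eigenvector, and all later residuals are zero.

\begin{algorithm}
\caption{RQI with inner tolerances $\xi_k$}\label{alg}
\begin{algorithmic}[1]
\STATE Input: a unit vector $u_0$.
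\FOR{$k=0,1,\ldots$}
\STATE Set $\theta_k=u_k^*Au_k$ and $r_k=(A-\theta_kI)u_k$.
\STATE Find $w_{k+1}$ with $\|(A-\theta_kI)w_{k+1}-u_k\|\le\xi_k$.
\STATE Set $u_{k+1}=w_{k+1}/\|w_{k+1}\|$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

As in \cite{bgs1}, we describe the iterates by their spectral weights. Define
$$
p_i^{(k)}=|x_i^*u_k|^2,\qquad E_kf=\sum_{i=1}^np_i^{(k)}f_i,\qquad
X_k=(\lambda_i-\theta_k)_{i=1}^n,
$$
so that $E_kX_k=0$, and put
$$
\rho_k=\|r_k\|,\quad a_k=E_k|X_k|,\quad s_k=\|w_{k+1}\|^{-1},\quad
\Delta_k=\theta_{k+1}-\theta_k,\quad \nu_k=\min_i|\lambda_i-\theta_k|.
$$
Then $\rho_k^2=E_kX_k^2\le1/4$ and $s_k^{-2}=E_kX_k^{-2}$. In this section we
assume that $\rho_0>0$ and that no shift used in a solve is an eigenvalue.
One step of RQI reads
\begin{equation}\label{step}
p_i^{(k+1)}=\frac{s_k^2}{(\lambda_i-\theta_k)^2}\,p_i^{(k)}.
\end{equation}
It follows that
\begin{equation}\label{moments}
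E_{k+1}X_k=\Delta_k=s_k^2E_kX_k^{-1},\quad E_{k+1}X_k^2=s_k^2,\quad
E_{k+1}X_k^3=0,\quad E_{k+1}X_k^4=s_k^2\rho_k^2 .
\end{equation}
Together with Jensen's inequality this gives
\begin{equation}\label{mono}
\rho_{k+1}^2+\Delta_k^2=s_k^2,\qquad \rho_{k+1}\le s_k\le a_k\le\rho_k,
\end{equation}
which contains the monotonicity theorem of \cite{pk}.

Relation \eqref{mono} controls the sum of the squares of the $\Delta_k$. Our
first result controls the sum of their absolute values, however many steps
are taken.

\begin{theorem}\label{variation}
Let $j\le k$ and $H=\log(\rho_j/\rho_k)$. Then
\begin{equation}\label{bv}
\sum_{m=j}^{k-1}\frac{|\Delta_m|}{\rho_m}\le 12H+3\sqrt H .
\end{equation}
\end{theorem}

\begin{proof}
Assume $j<k$ and put $\alpha_m=|\Delta_m|/\rho_m\le1$. Fix $m$ with $j<m<k$,
and write $D=\rho_{m-1}^2-\rho_{m+1}^2$ and $Z=X_m^2-s_m^2$. Since
$X_{m-1}=X_m+\Delta_{m-1}$ and $E_mX_{m-1}^3=0$, we have
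$E_mX_m^3=-3\rho_m^2\Delta_{m-1}-\Delta_{m-1}^3$. Expanding $Z^2$ gives
$E_m[Z^2/X_m]=E_mX_m^3+s_m^2\Delta_m$. Hence
\begin{equation}\label{rec}
(3\rho_m^2+\Delta_{m-1}^2)\,\Delta_{m-1}=s_m^2\Delta_m-E_m[Z^2/X_m].
\end{equation}
By \eqref{moments} and \eqref{mono}, we have $\Delta_{m-1}^2\le D$ and
\begin{align*}
E_m[Z^2/X_m^2]&=\rho_m^2-s_m^2\le D,\\
E_mX_m^4&=s_{m-1}^2\rho_{m-1}^2+6s_{m-1}^2\Delta_{m-1}^2-3\Delta_{m-1}^4
\le\rho_{m-1}^4+6\rho_{m-1}^2D,\\
E_mZ^2&\le E_mX_m^4-s_m^4\le\rho_{m-1}^4-\rho_{m+1}^4+6\rho_{m-1}^2D
\le8\rho_{m-1}^2D .
\end{align*}
The Cauchy--Schwarz inequality now yields $|E_m[Z^2/X_m]|\le3\rho_{m-1}D$,
and \eqref{rec} gives $\alpha_{m-1}\le\alpha_m/3+D/\rho_m^2$.

Let $\eta=\log(\rho_{m-1}/\rho_{m+1})$. If $\eta\le1/4$, then
$D/\rho_m^2\le2\eta\,e^{1/2}\le4\eta$. If $\eta>1/4$, then
$\alpha_{m-1}\le1<4\eta$. In both cases
$$
\alpha_{m-1}\le\tfrac13\alpha_m+4\log(\rho_{m-1}/\rho_{m+1}).
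$$
Summing over $m$ shows that the left-hand side of \eqref{bv} is at most
$12H+\frac32\alpha_{k-1}$. Finally,
$\alpha_{k-1}^2\le1-\rho_k^2/\rho_{k-1}^2\le2H$.
\end{proof}

Eigenvalues far from the shifts lose weight exponentially fast. The next
result shows that an eigenvalue close to the current shift cannot have lost
much.

\begin{theorem}\label{weights}
Let $j\le k$. If $|\lambda_i-\theta_k|\le a_k/4$, then
\begin{equation}\label{wlower}
p_i^{(k)}\ge\frac{a_k}{2a_j}\,p_i^{(j)} .
\end{equation}
Moreover, if $\theta_k$ is not an eigenvalue, then
\begin{equation}\label{invmom}
E_jX_k^{-2}\le 18\rho_j/s_k^3 .
\end{equation}
\end{theorem}

\begin{proof}
Let $\lambda=(\lambda_1,\ldots,\lambda_n)$, and for real $z$ define
$$
M_m(z)=\min\{E_m(\lambda-z)_+,\ E_m(z-\lambda)_+\}.
$$
If $z>\theta_m$, the first term is the smaller one, because the two terms
differ by $z-\theta_m$. Every eigenvalue that contributes to it satisfies
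$\lambda_l-\theta_m\ge z-\theta_m>0$. So \eqref{step} gives
$$
M_{m+1}(z)\le\frac{s_m^2}{(z-\theta_m)^2}\,M_m(z).
$$
By symmetry this also holds for $z<\theta_m$. Take $z=\lambda_i$ and compare
with \eqref{step} for $m=j,\ldots,k-1$. We obtain
$$
p_i^{(j)}M_k(\lambda_i)\le p_i^{(k)}M_j(\lambda_i).
$$
The function $M_m$ has Lipschitz constant one, and its maximum is
$M_m(\theta_m)=a_m/2$. Thus $M_j(\lambda_i)\le a_j/2$ and
$M_k(\lambda_i)\ge a_k/4$, which proves \eqref{wlower}.

The eigenvalues with $|\lambda_i-\theta_k|>s_k/4$ contribute at most
$16/s_k^2$ to $E_jX_k^{-2}$. By \eqref{wlower} and \eqref{mono}, the others
contribute at most $(2\rho_j/s_k)E_kX_k^{-2}=2\rho_j/s_k^3$. Since
$s_k\le\rho_j$, \eqref{invmom} follows.
\end{proof}

Taking $j=0$ in \eqref{invmom}, we see that the shifts keep away from the
spectrum as long as the residual is not small:
\begin{equation}\label{dist}
\nu_k^2\ \ge\ \tfrac19\,\rho_{k+1}^3\,\min_ip_i^{(0)} .
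\end{equation}

We now pass to logarithmic coordinates. That a step with a given shift is a
translation in these coordinates is familiar from the relation between the QR
algorithm and the Toda flow \cite{dnt}. Let $y\in\mathbb{R}^n$ represent the
weights $p_i=e^{y_i}/\sum_le^{y_l}$, and let $\theta(y)=\sum_ip_i\lambda_i$.
By \eqref{step}, RQI is the map
$$
T(y)_i=y_i-\log(\lambda_i-\theta(y))^2 ,
$$
defined when $\theta(y)$ is not an eigenvalue. Let $\Omega_K$ be the open set
on which $T^K$ is defined. By the \emph{run from $y$} we mean the weights,
shifts and residual norms belonging to $y,Ty,T^2y,\ldots$.

\begin{lemma}\label{jacobian}
The map $T^K$ is a diffeomorphism of $\Omega_K$ onto an open set, and its
Jacobian determinant is $3^K$ everywhere.
\end{lemma}

\begin{proof}
It suffices to treat $K=1$. If $y'=T(y)$, then $\theta=\theta(y)$ solves
$\sum_ie^{y_i'}(\lambda_i-\theta)^3=0$. The left-hand side is strictly
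decreasing in $\theta$. So $y'$ determines $\theta$, and hence $y$. The
derivative of $\theta$ in a direction $f$ is $E_0[X_0f]$, so that
\begin{equation}\label{DT}
DT(y)f=f+2\,E_0[X_0f]\,X_0^{-1}.
\end{equation}
This rank-one modification of $I$ has determinant $1+2E_0[X_0X_0^{-1}]=3$.
\end{proof}

Perturbations can grow exponentially under $T$. The central fact of this
section is that they grow only polynomially under its inverse.

\begin{theorem}\label{backward}
There is an absolute constant $C_1\ge1$ with the following property. Let
$0<\epsilon\le1/2$, and suppose that the run from $y\in\Omega_K$ satisfies
$\min_ip_i^{(0)}\ge\gamma$ and $\rho_K\ge\epsilon$. Then
$$
\|(DT^K(y))^{-1}\|_\infty\le(K+1)\,\gamma^{-1/2}\epsilon^{-C_1}.
$$
\end{theorem}

\begin{proof}
We may assume $K\ge1$. Let $\|f\|_\infty=1$. Put $f_0=(DT^K(y))^{-1}f$,
$f_j=DT^j(y)f_0$ and $c_j=E_j[X_jf_j]$. By \eqref{DT},
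\begin{equation}\label{fj}
f_j=f-2\sum_{m=j}^{K-1}c_mX_m^{-1}.
\end{equation}
Let $S_j=\sum_{m=j}^{K-1}c_m$ and $S_K=0$. Summation by parts gives
$$
\sum_{m=j}^{K-1}\frac{c_m}{X_m}=\frac{S_j}{X_j}
+\sum_{m=j+1}^{K-1}\frac{S_m\Delta_{m-1}}{X_mX_{m-1}} .
$$
Multiply \eqref{fj} by $X_j$, apply $E_j$ and use $c_j=S_j-S_{j+1}$. The
result is
\begin{equation}\label{Sj}
3S_j=S_{j+1}+E_j[X_jf]
-2\sum_{m=j+1}^{K-1}S_m\Delta_{m-1}\,E_j\Big[\frac{X_j}{X_mX_{m-1}}\Big].
\end{equation}

We estimate the last average for $j<m<K$. Since $12H+3\sqrt H\le15e^H$,
Theorem~\ref{variation} gives
$|\theta_{m-1}-\theta_j|\le15\rho_j^2/\rho_{m-1}\le15\rho_j^2/s_m$. Thus
$|X_j|\le|X_{m-1}|+15\rho_j^2/s_m$. By the Cauchy--Schwarz inequality,
\eqref{invmom} and $s_m\le s_{m-1}\le\rho_j$,
$$
E_j\Big|\frac{X_j}{X_mX_{m-1}}\Big|
\le\Big(\frac{18\rho_j}{s_m^3}\Big)^{1/2}
+\frac{15\rho_j^2}{s_m}\cdot\frac{18\rho_j}{s_m^3}
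\le275\,\frac{\rho_j^3}{s_m^4}.
$$

Define $Y_j=\max_{j\le m<K}|S_m|/\rho_m^3$ and
$$
\beta_m=\frac{|\Delta_{m-1}|\rho_m^3}{s_m^4}
\le\frac{|\Delta_{m-1}|}{\rho_{m-1}}\Big(\frac{\rho_{m-1}}{\rho_{m+1}}\Big)^4 .
$$
Write \eqref{Sj} for each index $l\ge j$, divide it by $\rho_l^3$, and take
the maximum over $l$. Since $|E_l[X_lf]|\le\rho_l$, we get
$$
3Y_j\le Y_j+\epsilon^{-2}+550\sum_{m=j+1}^{K-1}\beta_mY_m .
$$
The discrete Gronwall inequality, applied from $j=K-1$ down to $j=0$, yields
$$
Y_0\le\epsilon^{-2}\prod_{m=1}^{K-1}(1+275\beta_m)
\le\epsilon^{-2}\Big(\frac{\rho_0}{\rho_K}\Big)^8
\exp\Big(275\sum_{m=0}^{K-1}\frac{|\Delta_m|}{\rho_m}\Big).
$$
By Theorem~\ref{variation} the last sum is at most $16\log(1/\epsilon)$.
Hence $|c_m|\le2Y_0\le\epsilon^{-C}$ for all $m<K$. By \eqref{dist},
$\|X_m^{-1}\|_\infty\le3\gamma^{-1/2}\epsilon^{-3/2}$. Inserting both bounds
into \eqref{fj} with $j=0$ completes the proof.
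\end{proof}

It remains to make the instability of stagnation quantitative. Fix
$h=10^{-4}$ and $\kappa=12h+3\sqrt h=0.0312$. We call $y\in\Omega_L$
\emph{$(L,i)$-stagnant} if its run satisfies
$$
\rho_L\ge e^{-h}\rho_0\qquad\mbox{and}\qquad
\theta_0,\ldots,\theta_{L-1}\in(\lambda_i,\lambda_{i+1}).
$$
Let $\chi_i\in\mathbb{R}^n$ have its first $i$ entries equal to zero and the
others equal to one.

\begin{lemma}\label{thin}
If $y$ and $y+t\chi_i$ are both $(L,i)$-stagnant and $0<t\le h$, then
$t\le(25/26)^{L-1}$.
\end{lemma}

\begin{proof}
Mark the run from $y+t\chi_i$ with a tilde. All step indices below are less
than $L$. Put $d_j=\tilde\theta_j-\theta_j$ and $\rho=\tilde\rho_0$. The two
sets of initial weights differ by factors in $[e^{-h},e^h]$. Hence
$\rho_0\le e^{h/2}\rho$ and $|d_0|\le(e^h-1)\rho_0$. By
Theorem~\ref{variation},
\begin{equation}\label{close}
|\tilde\theta_j-\theta_m|\le\kappa\rho+|d_0|+\kappa\rho_0\le\rho/10 .
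\end{equation}
By \eqref{step}, $\tilde p^{(j)}$ is proportional to $e^{\phi_j}p^{(j)}$,
where
$$
\phi_j=t\chi_i+\sum_{m<j}\log\frac{X_m^2}{(X_m-d_m)^2}.
$$
So $E_jX_j=0$ implies $\tilde E_j[X_je^{-\phi_j}]=0$. Since
$\tilde E_jX_j=d_j$, we obtain
\begin{equation}\label{dj}
d_j=\tilde E_j\big[X_j(1-e^{-\phi_j})\big].
\end{equation}
Suppose that $d_m\ge0$ for all $m<j$. All shifts lie in the same gap, so
$\phi_j\ge0$ and $X_j>0$ to the right of the gap, while $\phi_j\le0$ and
$X_j<0$ to its left. Every term in the average \eqref{dj} is then
nonnegative, and $d_j\ge0$. By induction this holds for all $j$.

We keep only the terms in \eqref{dj} with $0<\tilde X_j\le4\rho$. Their
contribution to $\tilde E_j(\tilde X_j)_+=\tilde a_j/2$ is at least
$$
\frac{\tilde a_j}2-\frac{\tilde\rho_j^2}{4\rho}
\ge\frac{e^{-h}\rho}2-\frac\rho4\ge\frac\rho5 .
$$
For these terms $X_j\ge\tilde X_j$, and $0<X_m\le5\rho$ by \eqref{close}.
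Using $-\log(1-z)\ge z$, we find for them
$$
\phi_j\ge b_j:=t+\frac2{5\rho}\sum_{m<j}d_m .
$$
Therefore $\rho/10\ge d_j\ge(1-e^{-b_j})\rho/5$. This forces $b_j\le\log2$,
and then $d_j\ge\rho b_j/10$. Hence $b_{j+1}\ge\frac{26}{25}b_j$. Since
$b_0=t$ and $b_{L-1}\le1$, the claim follows.
\end{proof}

\section{Convergence of RQI from a random starting vector}\label{random}

Let $\|v\|\le1$ and $0<\sigma\le1$, and take
\begin{equation}\label{start}
u_0=\frac{v+\sigma g}{\|v+\sigma g\|},
\end{equation}
where $g$ has independent complex Gaussian entries of mean zero and variance
one. If $A$ and $v$ are real, $g$ may instead be a real standard Gaussian
vector, and we then take the $x_i$ real. The following is our main result.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $A$ be any
Hermitian matrix of order $n\ge2$, let $0<\epsilon,\delta\le1/2$, and put
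$N=n/(\epsilon\sigma\delta)$. With probability at least $1-\delta$, RQI
started from \eqref{start} satisfies
$$
\|r_k\|\le\epsilon\,(\lambda_n-\lambda_1)\qquad\mbox{for all }
k\ge C\log(1/\epsilon)\log N .
$$
\end{theorem}

\begin{proof}
Note that $N\ge8$. Set
$$
B=\lceil h^{-1}\log(1/\epsilon)\rceil,\qquad L=\lceil C_2\log N\rceil,\qquad
k=BL,\qquad\gamma=N^{-5},
$$
where the absolute constant $C_2\ge3$ is chosen at the end. By \eqref{mono}
it suffices to bound the probability that $\rho_k>\epsilon$.

\emph{Step 1: the starting distribution.} Put $\zeta_i=x_i^*(v+\sigma g)$ and
$y_i=\log|\zeta_i|^2$. The shifts and residual norms of RQI are those of the
run from $y$. Let $\mathcal G$ be the set of $y$ for which
$$
\|\zeta\|^2\le8n/\delta\qquad\mbox{and}\qquad
\min_i|\zeta_i|\ge\sigma\delta/(4n).
$$
The mean of $\|\zeta\|^2$ is at most $2n$, and
$\mathbb P(|\zeta_i|<z)\le z/\sigma$ for $z>0$. Hence
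$\mathbb P(y\notin\mathcal G)\le\delta/2$. On $\mathcal G$ we have
$\|\zeta\|\le N$ and $\min_ip_i^{(0)}\ge\gamma$.

From now on we condition on the phases $\zeta_i/|\zeta_i|$. All bounds will
be uniform in them. The conditional density of $y$ is
$$
q(y)=\mathrm{const}\cdot\prod_{i=1}^n
\exp\big(b\,y_i-b\,|\zeta_i-x_i^*v|^2/\sigma^2\big),
$$
with $b=1$ in the complex case and $b=1/2$ in the real case. If
$\|\zeta\|\le2N$, then
$\|\nabla\log q\|_1\le n+\|\zeta\|(\|\zeta\|+1)/\sigma^2\le N^4$. Therefore
\begin{equation}\label{density}
q(y')\ge q(y)/e\qquad\mbox{if }y\in\mathcal G\mbox{ and }
\|y'-y\|_\infty\le N^{-4}.
\end{equation}

\emph{Step 2: slow convergence implies stagnation.} Let $y\in\mathcal G$ and
$\rho_k>\epsilon$, so that $y\in\Omega_k$. Since
$\log(\rho_0/\rho_k)\le Bh$, there is a $K\in\{0,L,\ldots,(B-1)L\}$ with
$\rho_{K+L}\ge e^{-h}\rho_K$. By Theorem~\ref{variation}, the smallest
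interval containing $\theta_K,\ldots,\theta_{K+L-1}$ has length at most
$\kappa\rho_K$.

Suppose that this interval contains an eigenvalue $\lambda_l$. Then
$|\lambda_l-\theta_m|\le\kappa e^hs_m\le s_m/4$ for $K\le m<K+L$. By
\eqref{wlower} we have $p_l^{(K)}\ge\gamma\epsilon$, and \eqref{step} gives
$p_l^{(K+L)}\ge16^L\gamma\epsilon>1$, which is impossible. So these shifts
lie in one gap, and $y$ belongs to one of the at most $Bn$ sets
$$
\mathcal S_{K,i}=\{y\in\mathcal G\cap\Omega_{K+L}:\ \rho_K\ge\epsilon
\mbox{ and }T^Ky\mbox{ is }(L,i)\mbox{-stagnant}\}.
$$

\emph{Step 3: pulling back a perturbation.} Fix
$\mathcal S=\mathcal S_{K,i}$, and put
$$
\Lambda=k\,(e/\gamma)^{1/2}(2/\epsilon)^{C_1},\qquad
t_0=\frac1{2\Lambda N^4}\le h .
$$
We claim that, for $y\in\mathcal S$ and $0\le t\le t_0$, the point
$$
\Psi_t(y)=(T^K)^{-1}(T^Ky+t\chi_i)
$$
is defined and satisfies $\|\Psi_t(y)-y\|_\infty<N^{-4}$.

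By Lemma~\ref{jacobian}, the set of $t$ with these two properties is open and
contains zero. Suppose that it contains $[0,t_*)$ with $t_*\le t_0$. For
$t<t_*$, the run from $\Psi_t(y)$ has initial weights at least $\gamma/e$.
Its weights at step $K$ are at least $e^{-t}$ times those of the run from
$y$, so its residual norm at step $K$ is at least $\epsilon/2$.
Theorem~\ref{backward} gives $\|\frac{d}{dt}\Psi_t(y)\|_\infty\le\Lambda$.
Thus $\Psi_t(y)$ has a limit as $t\to t_*$, at distance at most $N^{-4}/2$
from $y$. By \eqref{dist}, the first $K$ shifts stay a fixed positive
distance from the spectrum, so the limit lies in $\Omega_K$. Hence $t_*$ has
both properties, and the claim follows.

\emph{Step 4: counting disjoint copies.} By Lemma~\ref{jacobian}, $\Psi_t$ is
injective and has Jacobian determinant $3^{-K}3^K=1$. So \eqref{density}
gives
$$
\mathbb P(\Psi_t\mathcal S)=\int_{\mathcal S}q(\Psi_t(y))\,dy
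\ge\mathbb P(\mathcal S)/e .
$$
Let $\tau=(25/26)^{L-1}$. Suppose that $\Psi_t(y)=\Psi_{t'}(y')$ with
$y,y'\in\mathcal S$ and $0\le t'<t\le t_0$. Then
$T^Ky'=T^Ky+(t-t')\chi_i$, and Lemma~\ref{thin} shows that $t-t'\le\tau$. The
sets $\Psi_t\mathcal S$ with $t\in\{0,2\tau,4\tau,\ldots\}\cap[0,t_0]$ are
therefore disjoint. There are at least $t_0/(2\tau)$ of them, so
$\mathbb P(\mathcal S)\le2e\tau/t_0$.

Sum over $K$ and $i$, and average over the phases. The numbers $B$, $n$,
$1/\gamma$ and $2/\epsilon$ are bounded by fixed powers of $N$, so
$$
\mathbb P(y\in\mathcal G,\ \rho_k>\epsilon)\le 2eBn\tau/t_0
\le N^{C}L\,(25/26)^{L},
$$
where $C$ does not depend on $C_2$. For a sufficiently large absolute $C_2$,
the right-hand side is at most $1/N\le\delta/2$.
\end{proof}

Theorem~\ref{main} covers the phase that precedes cubic convergence. Joining
it to the classical local estimate gives a bound for the whole run.

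\begin{theorem}\label{cubic}
Suppose that distinct eigenvalues of $A$ differ by at least
$\Gamma(\lambda_n-\lambda_1)$, and let $0<\epsilon,\delta\le1/2$. With
probability at least $1-\delta$, RQI started from \eqref{start} attains
\eqref{goal} within
$$
C\log\frac8\Gamma\,\log\frac{n}{\Gamma\sigma\delta}+\log_3\log\frac1\epsilon
$$
iterations.
\end{theorem}

\begin{proof}
By Theorem~\ref{main}, the first term suffices to reach $\rho_k\le\Gamma/8$.
Let $\mu$ be the eigenvalue nearest to $\theta_k$, so that
$|\mu-\theta_k|=\nu_k\le\rho_k$. We may assume $\nu_k>0$. The eigenvalues
$\lambda_i\ne\mu$ satisfy $|\lambda_i-\theta_k|\ge\Gamma':=7\Gamma/8$ and
$|\lambda_i-\mu|\le\frac87|\lambda_i-\theta_k|$. Their total weight $\omega$
is at most $\rho_k^2/\Gamma'^2\le1/49$. From $E_kX_k=0$ we get
$(1-\omega)\nu_k\le\rho_k^2/\Gamma'$, and clearly
$s_k\le\nu_k/\sqrt{1-\omega}$. By \eqref{step},
$$
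\rho_{k+1}\le\|(A-\mu I)u_{k+1}\|\le\tfrac87s_k\sqrt\omega
\le2\rho_k^3/\Gamma^2 .
$$
So $\sqrt2\rho_k/\Gamma$, which is less than $1/e$, is at least cubed in each
further step.
\end{proof}

{\bf Remark 1}. The bound in Theorem~\ref{main} is linear in
$\log(1/\delta)$, so the number of iterations has an exponential tail. For a
uniform start its mean is $O(\log\frac1\epsilon\log\frac n\epsilon)$,
uniformly over all Hermitian matrices. Letting $\delta\to0$ in
Theorem~\ref{cubic} recovers the almost everywhere convergence proved in
\cite{bs89}.

{\bf Remark 2}. Reduce $A$ to tridiagonal form by a unitary matrix with last
column $u_0$. The QR algorithm with the Rayleigh shift then carries out RQI,
and its last off-diagonal entry has modulus $\|r_k\|$
\cite[Chapter 8]{parlettbook}. Theorem~\ref{main} therefore also bounds the
number of QR steps before the first deflation.

\section{Global convergence of the inexact RQI}\label{inexact}

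We now allow $\xi_k>0$. The results of this section use only the norms of the
inner residuals. They apply to MINRES and to any other inner solver, with or
without preconditioning.

\begin{theorem}\label{inexactmain}
There is an absolute constant $C$ with the following property. In the setting
of Theorem~\ref{main}, let $k=\lceil C\log(1/\epsilon)\log N\rceil$ and
$\xi=N^{-Ck}$. With probability at least $1-\delta$, every run of
Algorithm~\ref{alg} from \eqref{start} with tolerances $\xi_j\le\xi$ attains
\eqref{goal} within $k$ outer iterations.
\end{theorem}

\begin{proof}
Mark the inexact iterates with a tilde, and put $e_j=\|\tilde u_j-u_j\|$.
Apply the proof of Theorem~\ref{main} with $\epsilon/2$. With probability at
least $1-\delta$, the exact run satisfies $\rho_k\le\epsilon/2$ and
$\min_ip_i^{(0)}\ge\gamma:=(2N)^{-5}$. Put $\nu=\epsilon^2\sqrt\gamma/100$,
and take $C$ so large that $\xi\le(\nu/13)^{k+1}$. Let $m\le k$ be the first
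index with $\rho_m\le\epsilon/2$ or $\nu_m<\nu$.

Let $j<m$, and suppose that $e_j\le\nu/4$. Since
$|\tilde\theta_j-\theta_j|\le2e_j$, we have
$\|(A-\tilde\theta_jI)^{-1}\|\le2/\nu$. Since $\|w_{j+1}\|\ge1$,
$$
\|(A-\tilde\theta_jI)(\tilde w_{j+1}-w_{j+1})\|
\le\xi+e_j+2e_j\|w_{j+1}\|\le3(e_j+\xi)\|w_{j+1}\| .
$$
Hence
$e_{j+1}\le2\|\tilde w_{j+1}-w_{j+1}\|/\|w_{j+1}\|\le12(e_j+\xi)/\nu$. By
induction, $e_j+\xi\le(13/\nu)^j\xi\le\nu/13$ for all $j\le m$.

If $\rho_m\le\epsilon/2$, then $\|\tilde r_m\|\le\rho_m+e_m\le\epsilon$.
Otherwise $m<k$, and $|\lambda_i-\theta_m|<\nu$ for some $i$. Because
$|X_m|\le1$, we have $a_m\ge\rho_m^2\ge\epsilon^2/4$. So \eqref{wlower}
applies and gives $|x_i^*u_m|\ge\epsilon\sqrt\gamma/2=50\nu/\epsilon$. It
follows that
$$
2\nu\|\tilde w_{m+1}\|\ge|x_i^*(A-\tilde\theta_mI)\tilde w_{m+1}|
\ge50\nu/\epsilon-e_m-\xi\ge49\nu/\epsilon .
$$
Therefore $\|\tilde r_{m+1}\|\le(1+\xi)/\|\tilde w_{m+1}\|\le\epsilon$.
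\end{proof}

The theorem asks for $O(\log(1/\epsilon)\log^2N)$ digits in each inner
residual. For a linearly convergent inner solver, this costs a
polylogarithmic factor more than a fixed tolerance. Section~\ref{example}
shows that the theorem is false with a fixed tolerance.

A fixed tolerance does suffice if the update may be changed. The reason goes
back to the description of stagnation in \cite{pk}: two successive iterates
are then close to the two bisectors, so their sum and difference are good
approximate eigenvectors.

\begin{theorem}\label{fixed}
Let $\xi_k\le0.1$, and change Algorithm~\ref{alg} as follows. Whenever
$\|r_k\|\,\|w_{k+1}\|<3/2$, let $u_{k+1}$ be the longer of the two vectors
$u_k\pm\|r_k\|w_{k+1}$, normalized. Then $\|r_{k+1}\|\le\frac34\|r_k\|$ for
every starting vector and every $k$.
\end{theorem}

\begin{proof}
Scale $A$ so that $\|r_k\|=1$. Write $(A-\theta_kI)w_{k+1}=u_k+d$ with
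$\|d\|\le0.1$, and put $\omega=\|w_{k+1}\|$. If $\omega\ge3/2$, then
$\|r_{k+1}\|\le1.1/\omega<3/4$.

Let $\omega<3/2$. From $r_k^*w_{k+1}=1+u_k^*d$ we get $\omega\ge0.9$ and
$\|r_k-w_{k+1}\|^2\le\omega^2-0.8$. Furthermore,
$$
(A-(\theta_k\pm1)I)(u_k\pm w_{k+1})=r_k-w_{k+1}\pm d,
$$
and the longer of $u_k\pm w_{k+1}$ has norm at least $\sqrt{1+\omega^2}$.
The Rayleigh quotient minimizes the residual norm over all shifts, so
$$
\|r_{k+1}\|\le\frac{\sqrt{\omega^2-0.8}+0.1}{\sqrt{1+\omega^2}}
\le\sqrt{\frac{1.45}{3.25}}+\frac{0.1}{\sqrt{1.81}}<\frac34 .
$$
\end{proof}

Near an eigenvector $\|w_{k+1}\|$ is at least of order $\|r_k\|^{-2}$. The
change in Theorem~\ref{fixed} is then inactive, and the local theory of the
inexact RQI applies as it stands.

\section{An example and lower bounds}\label{example}

Let $n\ge4$ be even, let $A=\mathrm{diag}(I_{n/2},-I_{n/2})$, and let $u_0$
be uniformly distributed on the real or complex unit sphere. Then
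$(1+\theta_0)/2$ has a symmetric beta distribution. The variance of
$\theta_0$ is at most $2/n$, and its density is nonincreasing in
$|\theta_0|$. Chebyshev's inequality at $t=\sqrt{8/n}$, together with this
monotonicity, gives
\begin{equation}\label{beta}
\mathbb P(|\theta_0|\le t)\ge\tfrac34\min\{1,\ t\sqrt{n/8}\},\qquad t>0 .
\end{equation}

We first consider the exact RQI. By \eqref{step},
$$
\theta_{k+1}=\frac{3\theta_k+\theta_k^3}{1+3\theta_k^2},\qquad
\|r_k\|^2=1-\theta_k^2 .
$$
Thus $|\theta_k|\le3^k|\theta_0|$, and \eqref{beta} yields
$$
\mathbb P\big(\|r_k\|\ge\sqrt3/2\big)
\ge\tfrac34\min\{1,\ 3^{-k}\sqrt{n/32}\}.
$$
For $\epsilon\le0.4$ and $\delta\le1/2$, attaining \eqref{goal} with
probability $1-\delta$ therefore requires
$$
k\ge\log_3\frac{\sqrt n}{8\delta}.
$$
So, for each fixed $\epsilon\le0.4$, the order $\log(n/\delta)$ in
Theorem~\ref{main} is optimal.

Next we allow one inexact solve. Let $u^+$ and $u^-$ be the two halves of
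$u_0$, and put $\hat u=(u^+/\|u^+\|,\,u^-/\|u^-\|)/\sqrt2$. Then
$\|\hat u-u_0\|\le|\theta_0|$, and $w_1=A\hat u$ satisfies
$$
\|(A-\theta_0I)w_1-u_0\|\le2|\theta_0| .
$$
By \eqref{beta}, this $w_1$ is admissible with probability at least $3/4$
when $\xi_0\ge6/\sqrt n$. It gives $\theta_k=0$ and $\|r_k\|=1$ for all
$k\ge1$, even if all later systems are solved exactly. A global theorem for
Algorithm~\ref{alg} that covers all inner solvers must therefore use a
tolerance that tends to zero as $n$ grows. The example says nothing against
MINRES in particular, which solves these systems exactly in two steps.

\section{Concluding remarks}\label{conc}

We have shown that, from a random or slightly perturbed starting vector, the
unmodified RQI finds an approximate eigenpair of every Hermitian matrix in
polylogarithmically many iterations. This turns the qualitative theorems of
\cite{pk,bs89} into a complexity bound, and the bound carries over to the
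inexact RQI. We have not tried to optimize the absolute constants, and those
produced by the proof are large.

Several questions remain. We do not know whether the product of logarithms in
\eqref{mainbound} can be replaced by their sum. For the inexact RQI there is
a gap between the sufficient tolerance in Theorem~\ref{inexactmain} and the
necessary one in Section~\ref{example}. Our results also leave open whether
Algorithm~\ref{alg} with MINRES and a fixed tolerance converges from almost
every starting vector.

Theorem~\ref{weights} and Lemma~\ref{thin} use the ordering of the real line,
so normal matrices would require another argument. For real nonsymmetric
matrices and real starting vectors no result of this kind is possible,
because RQI can fail on an open set of starting vectors \cite{bs90}.

\end{document}
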